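\documentclass[10pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Calder\'on's problem in two dimensions\\ for integrable conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a scalar conductivity $\gamma$ in a planar domain is determined by measurements on an arbitrary open part of the boundary as soon as $\gamma$ and $1/\gamma$ are integrable. Both integrability conditions are sharp. Even for measurements on the whole boundary, the best previous condition of this kind was double exponential integrability.
\end{abstract}

Let $\Omega\subset\mathbb R^2$ be a bounded domain whose boundary consists of finitely many smooth closed curves, and let $\Gamma$ be any non-empty relatively open subset of $\partial\Omega$. We study the conductivity equation
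\begin{equation}\label{cond}
\operatorname{div}(\gamma\nabla u)=0\quad\mbox{in }\Omega,
\end{equation}
where the measurable function $\gamma:\Omega\to(0,\infty)$ is subject only to
\begin{equation}\label{L1}
\gamma\in L^1(\Omega),\qquad 1/\gamma\in L^1(\Omega).
\end{equation}
The first condition says that Lipschitz functions have finite energy. The second says that vector fields of finite energy are integrable.

As in Astala, Lassas and P\"aiv\"arinta \cite{ALP2}, the measurements are described by energies. For $p=1$ or $p=\infty$ put
\begin{equation}\label{Q}
Q^p_{\gamma,\Omega}(g)=\inf\left\{\int_\Omega\gamma|\nabla u|^2dx;\ u\in W^{1,p}(\Omega),\ u|_{\partial\Omega}=g\right\}\in[0,\infty].
\end{equation}
The {\it partial data} are the values of $Q^p_{\gamma,\Omega}$ on the real functions $g\in H^{1/2}(\partial\Omega)\cap L^\infty(\partial\Omega)$ with $\operatorname{supp}g\subset\Gamma$. The definition in \cite{ALP2} is the one with $p=1$. Under (\ref{L1}) smooth functions need not be dense in the energy space (Zhikov \cite{Z}), so the two definitions may differ, and we treat both. For smooth positive $\gamma$, either one carries the same information as the Cauchy data on $\Gamma$ of the solutions of (\ref{cond}) which vanish on $\partial\Omega\setminus\Gamma$. In that case $\sqrt\gamma\,u$ solves the Schr\"odinger equation $(\Delta+q)v=0$ with $q=-\Delta\sqrt\gamma/\sqrt\gamma$.

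Calder\'on \cite{C} asked whether such data, with $\Gamma=\partial\Omega$, determine $\gamma$. Our purpose is to find exactly how much integrability a positive answer requires, for every $\Gamma$. For an arbitrary subboundary, uniqueness was first proved by Imanuvilov, Uhlmann and Yamamoto \cite{IUY}, and on Riemann surfaces by Guillarmou and Tzou \cite{GT}. Imanuvilov and Yamamoto \cite{IY} lowered the regularity to $q\in W^{1,s}$, $s>2$, which amounts to three derivatives of $\gamma$. Bounded conductivities in simply connected domains are treated in \cite{ALP1}, where the local Neumann-to-Dirichlet map is given in addition.

For $\Gamma=\partial\Omega$, the theorems of Nachman \cite{N} and of Brown and Uhlmann \cite{BU} were followed by that of Astala and P\"aiv\"arinta \cite{AP}, which covers $\gamma,1/\gamma\in L^\infty$. Beyond this class, uniqueness is proved in \cite{ALP2} under the condition
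$$
\int_\Omega\exp\big(\exp(c(\gamma+1/\gamma))\big)dx<\infty\quad\mbox{for some }c>0.
$$
The same paper shows that cloaking by blow-up of a point requires a non-integrable conductivity. Unbounded conductivities with one derivative were handled by C\^arstea and Wang \cite{CW1} and by Nachman, Regev and Tataru \cite{NRT}, who reach $\log\gamma\in H^1_0(\Omega)$. All these classes are contained in (\ref{L1}). For potentials, the line of work begun by Bukhgeim \cite{Bu} has recently reached $q\in L^s$, $s>1$, see \cite{CW2,F}.

In higher dimensions smooth conductivities are determined by the full data (Sylvester and Uhlmann \cite{SU}), but integrability alone is not enough. A three-dimensional counterexample with $\gamma,1/\gamma\in L^\infty$ is given in the preprint \cite{O}. Chen, Jiang, Liu and Tao \cite{CJLT} study the borderline there in Sobolev scales, including unbounded conductivities.

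We prove the following.

\begin{theorem}\label{main}
Let $p\in\{1,\infty\}$ and let $\gamma,\widetilde\gamma$ satisfy (\ref{L1}). If
$$
Q^p_{\gamma,\Omega}(g)=Q^p_{\widetilde\gamma,\Omega}(g)\quad\mbox{for all }g\in H^{1/2}(\partial\Omega)\cap L^\infty(\partial\Omega)\mbox{ with }\operatorname{supp}g\subset\Gamma,
$$
then $\gamma=\widetilde\gamma$ almost everywhere in $\Omega$.
\end{theorem}

The familiar shielding by an insulating or a conducting ring shows that neither half of (\ref{L1}) can be weakened, even for full data.

\begin{theorem}\label{sharp}
Let $\Omega$ be the unit disc, $\Gamma=\partial\Omega$, and let $\Theta:[0,\infty)\to[0,\infty)$ be nondecreasing with $\liminf_{t\to\infty}\Theta(t)/t=0$. Each of the classes
$$
\{\gamma\in L^\infty,\ \Theta(1/\gamma)\in L^1\},\qquad \{1/\gamma\in L^\infty,\ \Theta(\gamma)\in L^1\}
$$
contains two different conductivities with the same data, for both $p=1$ and $p=\infty$.
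\end{theorem}

It matters that $\gamma$ is scalar. For matrix conductivities, uniqueness up to a change of variables already fails under a subexponential integrability condition \cite{ALP2}.

We deduce Theorem \ref{main} from a statement about smooth conductivities, in which nothing is assumed about their behavior outside the set $G$. The inaccessible part of the boundary will be placed outside $G$.

\begin{theorem}\label{core}
Let $G\subset\C$ be a connected open set containing $\{|z|\ge 3/4\}$. Let $\sigma_n,\widetilde\sigma_n$ be smooth positive functions on $\C$, equal to $1$ for $|z|\ge3/4$, and let $\sigma,\widetilde\sigma:G\to(0,\infty)$ be such that
\begin{equation}\label{conv}
\sigma_n^{\pm1}\to\sigma^{\pm1},\qquad \widetilde\sigma_n^{\pm1}\to\widetilde\sigma^{\pm1}\quad\mbox{in }L^1_{loc}(G).
\end{equation}
Denote by $\Lambda_n,\widetilde\Lambda_n$ their Dirichlet-to-Neumann maps in the unit disc. If
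\begin{equation}\label{data}
\int_{|z|=1}h\,(\Lambda_n-\widetilde\Lambda_n)h\,ds\to0\quad\mbox{for every smooth real }h,
\end{equation}
then $\sigma=\widetilde\sigma$ almost everywhere in $G$.
\end{theorem}

From \cite{AP} we take the complex geometrical optics solutions, the $\overline\partial$-equation in their parameter $k$, and the idea of counting the zeros of a difference of two logarithms. Two further arguments are needed. In the Fourth Step an area estimate shows that the phases of these solutions become holomorphic in $G$ as $k\to\infty$. It replaces the singular integral estimates of \cite{AP,ALP2} and uses only (\ref{conv}). The limiting phase is not explicit unless $G=\C$. In the Fifth Step we nevertheless compute the required winding number, by the Schwarz lemma and analytic continuation in $z$.

\medskip
{\bf Notations.}
We write $z=x_1+ix_2$ and $\nabla^\perp=(-\partial_{x_2},\partial_{x_1})$. The disc with center $z$ and radius $r$ is $B(z,r)$, and $B_r=B(0,r)$. The area of a set $E$ is $|E|$, and $\partial_\nu$ is the outer normal derivative. For a complex function $f$, the Jacobian is $J_f$ and $|Df|^2=|\nabla\re f|^2+|\nabla\im f|^2$, so that $4|\partial_{\bar z}f|^2=|Df|^2-2J_f$. A tilde marks objects belonging to the second conductivity.

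We call $f$ a {\it $\sigma$-solution} if $\nabla\im f=\sigma\nabla^\perp\re f$. Then
\begin{equation}\label{dist}
|Df|^2=(\sigma+1/\sigma)J_f,
\end{equation}
and (\ref{dist}) also holds for any holomorphic function of $f$. Moreover $-if$ is a $1/\sigma$-solution. For smooth positive $\sigma$, a $\sigma$-solution is locally quasiregular and so obeys the argument principle. Standard facts on quasiregular maps can be found in \cite{AIM}.

\medskip
{\bf Proof.} The first six steps prove Theorem \ref{core}, the next two Theorem \ref{main}, and the last one Theorem \ref{sharp}.

\medskip
{\bf First Step.}\\
We begin with a compactness property of homeomorphisms.

\begin{lemma}\label{comp}
Let $\varphi_j$ be smooth orientation preserving homeomorphisms of $\C$ such that $|\varphi_j(z)-z|\le4$ and $|D\varphi_j|^2\le K_jJ_{\varphi_j}$, where $K_j$ converges in $L^1_{loc}(G)$. Then a subsequence converges almost everywhere in $G$ and weakly in $W^{1,1}_{loc}(G)$ to a function $\varphi$, in such a way that:

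(a) for almost every $z\in G$ we have $\varphi_j(z_j)\to\varphi(z)$ whenever $z_j\to z$;

(b) if $\varphi$ is continuous, the convergence is locally uniform in $G$.
\end{lemma}

{\it Proof.} If $L\subset G$ is compact, then
\begin{equation}\label{area}
\int_LJ_{\varphi_j}dx=|\varphi_j(L)|\le\pi\big(\max_L|z|+4\big)^2=:C_L^2.
\end{equation}
Hence $\int_E|D\varphi_j|dx\le C_L(\int_EK_jdx)^{1/2}$ for measurable $E\subset L$, and the derivatives are equi-integrable on $L$. The theorems of Rellich and Dunford--Pettis give a subsequence which converges as stated, and for which $|D\varphi_j|$ has a weak limit $m$ in $L^1_{loc}(G)$.

Let $w_j$ be one of $\pm\re\varphi_j$, $\pm\im\varphi_j$, and let $w$ be its limit. Since $\varphi_j$ is open, $w_j$ obeys the maximum and minimum principles. Its oscillation on $B(z,r)$ is therefore at most its variation along any larger concentric circle, whence
\begin{equation}\label{osc}
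\operatorname*{osc}_{B(z,r)}w_j\le\frac1r\int_{B(z,2r)}|\nabla w_j|dx.
\end{equation}
At a Lebesgue point of $m$, the upper limit of the right side as $j\to\infty$ is $O(r)$. Together with the convergence almost everywhere this gives (a).

If (b) fails, then for one of the four choices of $w_j$ there are $\epsilon>0$ and $z_j\to z\in G$ with $w_j(z_j)\ge w(z)+3\epsilon$ along a subsequence. Choose $r$ so that $B(z,2r)\Subset G$ and $|w-w(z)|<\epsilon$ in this disc. The sets $E_j=B(z,2r)\cap\{w_j>w(z)+2\epsilon\}$ have area tending to zero. For large $j$, every circle $\partial B(z,s)$ with $r<s<2r$ contains a point where $w_j\ge w(z)+3\epsilon$. Except for a set of $s$ of measure $o(1)$, it also contains a point outside $E_j$. Thus $\int_{E_j}|\nabla w_j|dx\ge\epsilon(r-o(1))$, contrary to equi-integrability. $\square$

\medskip
{\bf Second Step.}\\
In this step $\sigma$ denotes any smooth positive function equal to $1$ for $|z|\ge3/4$. We quote the following from \cite[Sections 4--6]{AP}, see also \cite[Chapter 18]{AIM}. For $k,a\in\C$ there is a unique $\sigma$-solution in $\C$ with
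$$
f^a(z,k)=e^{kz}(a+O(1/z))\quad\mbox{as }z\to\infty.
$$
It is real linear in $a$ and continuous in $(z,k)$, the remainder is locally uniform in $k$, and $f^a(z,0)=a$. The function $u=\re f^1-i\re f^i$ is smooth in $k$ and satisfies
\begin{equation}\label{dbar}
\partial_{\bar k}u(z,k)=\tau(k)\overline{u(z,k)},\qquad|\tau(k)|\le1,
\end{equation}
with $\tau$ independent of $z$. (In the notation of \cite{AP}, $f^1=f_\mu$ and $f^i=if_{-\mu}$ with $\mu=(1-\sigma)/(1+\sigma)$, and our $k$ is their $ik$.) We need some consequences whose constants do not depend on $\sigma$.

Let $|a|=1$. By the argument principle $f^a$ has no zeros. Take the continuous logarithm of $f^a/a$ which vanishes for $k=0$, and for $k\ne0$ write it as $k\varphi^a(z,k)$. Thus
$$
f^a=ae^{k\varphi^a},\qquad\varphi^a(z,k)=z+O(1/z).
$$
The map $\varphi^a(\cdot,k)$ is smooth and quasiregular of degree one, so it is a homeomorphism of $\C$. It satisfies (\ref{dist}) and is conformal outside $B_1$. By Koebe's theorem for such maps, $|\varphi^a|\le2$ on $\overline B_1$. With the maximum principle in the exterior this yields
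\begin{equation}\label{koebe}
|\varphi^a(z,k)-z|\le3,\qquad z\in\C.
\end{equation}

Fix $(z,k)$. The real linear map $a\mapsto f^a(z,k)$ is invertible. Its determinant is positive, since the map is the identity for $k=0$. Its real part is $\re(au)$, so $u\ne0$. It follows that the map $au\mapsto f^a$ has the form
$$
w_1+iw_2\mapsto w_1+i(bw_1+cw_2),\qquad b\in\mathbb R,\quad c>0.
$$
The eigenvalues are $1$ and $c$. Hence $f^a/(au)$ is never a negative number, and it equals $1$ for some $a$ with $|a|=1$. Let $\delta(z,k)$ be the continuous logarithm of $u$ with $\delta(z,0)=0$. We conclude that for $k\neq0$
\begin{equation}\label{compare}
\begin{array}{l}
|\im(\delta(z,k)-k\varphi^a(z,k))|<\pi\quad\mbox{for every }a\mbox{ with }|a|=1,\\[2pt]
\delta(z,k)=k\varphi^a(z,k)\quad\mbox{for some such }a=a(z,k).
\end{array}
\end{equation}
By (\ref{dbar}), (\ref{koebe}) and (\ref{compare}),
\begin{equation}\label{delta}
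\partial_{\bar k}\delta=\tau e^{-2i\im\delta},\qquad|\delta(z,k)-kz|\le3|k|.
\end{equation}

\medskip
{\bf Third Step.}\\
We apply this construction to $\sigma_n$, obtaining $f_n^a,\varphi_n^a,u_n,\delta_n,\tau_n$, and let $n\to\infty$. We use repeatedly that a family of functions of $k$ which is locally bounded and has bounded $\partial_{\bar k}$ derivatives is bounded in $W^{1,4}_{loc}(\C)$, and hence is precompact for locally uniform convergence.

The functions $f_n^a$ are locally bounded, and holomorphic for $|z|>3/4$. They are equicontinuous in $k$, by (\ref{dbar}) for $\sigma_n$ and for $1/\sigma_n$. After passing to a subsequence, $f_n^a\to f^a$ and $\delta_n(z,k)\to\delta_z(k)$ locally uniformly in $\{|z|>3/4\}\times\C$, and $\tau_n\to\tau$ weakly-$*$ in $L^\infty(\C)$. We arrange the same for $\widetilde\sigma_n$. We claim that
\begin{equation}\label{ext}
f^a=\widetilde f^a\quad\mbox{and}\quad\delta_z=\widetilde\delta_z\quad\mbox{for }|z|>3/4,\qquad\tau=\widetilde\tau.
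\end{equation}

A smooth function $b$ on $\partial B_1$ is the trace of a $\sigma_n$-solution in $B_1$ exactly when $\partial_\theta\im b=\Lambda_n\re b$. By the maximum principle and estimates for harmonic functions in an annulus, $\Lambda_n$ and $\widetilde\Lambda_n$ are bounded from $C^{l+2}$ to $C^l$ uniformly in $n$. So (\ref{data}) and polarization give $(\Lambda_n-\widetilde\Lambda_n)h\to0$ in $C^\infty$ for smooth $h$. Put $b=f^a(\cdot,k)-\widetilde f^a(\cdot,k)$. Then $\Lambda_n\re b\to\partial_\theta\im b$ uniformly on $\partial B_1$. Thus $b|_{\partial B_1}$ is a uniform limit of traces of $\sigma_n$-solutions, and its winding number about any point off this curve is nonnegative. If $b\not\equiv0$, then $e^{-kz}b$ has a zero of finite positive order at infinity. On a fixed large circle $b$ then has negative winding number about all points near $0$. This contradicts the argument principle in the annulus between the two circles. Hence $f^a=\widetilde f^a$, and so $\delta_z=\widetilde\delta_z$. Equation (\ref{delta}) passes to the limit and gives $\tau=\widetilde\tau$.

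Let $\mathcal S$ be the set of continuous functions $\delta:\C\to\C$ such that
$$
\partial_{\bar k}\delta=\tau e^{-2i\im\delta},\qquad|\delta(k)|\le C|k|\quad\mbox{for some }C.
$$
Now apply Lemma \ref{comp} to $\varphi_n^a(\cdot,k)$ and $\widetilde\varphi_n^a(\cdot,k)$, for $a\in\{1,i\}$ and nonzero $k\in\mathbb Q+i\mathbb Q$, and pass to a diagonal subsequence. We denote the limits in $G$ by $\varphi^a,\widetilde\varphi^a$ and set $f^a=ae^{k\varphi^a}$, $\widetilde f^a=ae^{k\widetilde\varphi^a}$.

For any $z\in\C$, let $\mathcal S_z$ be the set of all locally uniform limits of $\delta_n(z_n,\cdot)$ along subsequences, with $z_n\to z$. By (\ref{delta}) and (\ref{ext}), $\mathcal S_z$ and $\widetilde{\mathcal S}_z$ are non-empty subsets of the same set $\mathcal S$. They have two further properties.

First, for $k\ne0$ and $w\in\C$, the bound in (\ref{delta}) and Brouwer's theorem give $z_n$ with $|z_n-w/k|\le3$ and $\delta_n(z_n,k)=w$. Therefore
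\begin{equation}\label{onto}
\mbox{there are }\zeta\in\C\mbox{ and }\delta\in\mathcal S_\zeta\mbox{ with }\delta(k)=w.
\end{equation}
Second, by Lemma \ref{comp}(a), for almost every $z\in G$ each $\delta\in\mathcal S_z$ satisfies
\begin{equation}\label{good}
e^{\delta(k)}=\re f^1(z,k)-i\re f^i(z,k),\qquad k\in(\mathbb Q+i\mathbb Q)\setminus\{0\}.
\end{equation}
For such $z$ the set $\mathcal S_z$ consists of a single function $\delta_z$. We call $z\in G$ {\it regular} if this holds for both sequences. All points with $|z|>3/4$ are regular.

\medskip
{\bf Fourth Step.}\\
Here we find the behavior of the phases for large $k$.

\begin{lemma}\label{hol}
Let $n_j\to\infty$, $|k_j|\to\infty$, $|a_j|=1$ and $\varphi_j=\varphi^{a_j}_{n_j}(\cdot,k_j)$. A subsequence converges, locally uniformly in $G$ and weakly in $W^{1,1}_{loc}(G)$, to a holomorphic function $\varphi=z+O(1/z)$. Along this subsequence, if $z\in G$, $\zeta_j\in\C$ and $\varphi_j(\zeta_j)\to\varphi(z)$, then $\zeta_j\to z$.
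\end{lemma}

{\it Proof.} Let $\varphi$ be a limit given by Lemma \ref{comp}. Fix $t>0$ and let $T_tw=t\re w+i\im w$. This diffeomorphism of $\C\setminus\{0\}$ lifts through the exponential map to a diffeomorphism of $\C$ at a bounded distance from the identity. Hence
$$
T_t\big(a_je^{k_j\varphi_j}\big)=a_je^{k_j\psi_j},\qquad|\psi_j-\varphi_j|\le C_t/|k_j|,
$$
where $\psi_j$ is again a smooth homeomorphism of $\C$. The left side is a $\sigma_{n_j}/t$-solution. By (\ref{dist}),
$$
|D\psi_j|^2=\Big(\frac{\sigma_{n_j}}t+\frac t{\sigma_{n_j}}\Big)J_{\psi_j},\qquad
4|\partial_{\bar z}\psi_j|^2=\frac{(\sigma_{n_j}-t)^2}{t\sigma_{n_j}}J_{\psi_j}.
$$
For large $j$ we have $|\psi_j-z|\le4$. So $\psi_j$ tends weakly in $W^{1,1}_{loc}(G)$ to the same limit $\varphi$, whatever $t$ is. By (\ref{area}) for $\psi_j$, the Cauchy--Schwarz inequality and (\ref{conv}),
\begin{equation}\label{key}
\int_E|\partial_{\bar z}\varphi|dx\le C_L\left(\int_E\frac{(\sigma-t)^2}{t\sigma}dx\right)^{1/2}
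\end{equation}
for every $t>0$ and every measurable subset $E$ of a compact set $L\subset G$. The constant does not depend on $t$.

Given $M>1$ and small $\epsilon>0$, cover $L\cap\{1/M\le\sigma\le M\}$ by $N\le C_M/\epsilon$ disjoint sets of the form $E_l=L\cap\{t_l\le\sigma<(1+\epsilon)t_l\}$. Using (\ref{key}) on $E_l$ with $t=t_l$, we get
$$
\int_{L\cap\{1/M\le\sigma\le M\}}|\partial_{\bar z}\varphi|dx\le C_L\epsilon\sum_l|E_l|^{1/2}\le C_L\epsilon\sqrt{N|L|}=O(\sqrt\epsilon).
$$
Thus $\partial_{\bar z}\varphi=0$ almost everywhere. Since $\varphi\in W^{1,1}_{loc}(G)$, it is holomorphic by Weyl's lemma. The convergence is locally uniform by Lemma \ref{comp}(b). The bound $|\varphi_j-z|\le3/|z|$ for $|z|\ge1$ passes to the limit, and in particular $\varphi$ is not constant.

Finally, take a small circle about $z$ on which $\varphi\ne\varphi(z)$. For large $j$, its image under $\varphi_j$ has positive winding number about $\varphi_j(\zeta_j)$. As $\varphi_j$ is injective on $\C$, the point $\zeta_j$ lies inside the circle. $\square$

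\medskip
For $\delta\in\mathcal S$ put $\delta^R(k)=\delta(Rk)/R$. These functions are bounded in $W^{1,4}_{loc}(\C)$. Let $Z$ be a countable dense subset of $\{|z|>1\}$. Fix integers $R_j\to\infty$ such that $\delta_z^{R_j}$ converges locally uniformly for every $z\in Z$.

Fix $k\ne0$, and choose $N_j\ge j$ such that $|\delta_n(z,R_jk)-\delta_z(R_jk)|\le1$ for $n\ge N_j$ and $1\le|z|\le j$. Consider any sequence
\begin{equation}\label{seq}
\varphi_j=\varphi_{n_j}^{a_j}(\cdot,R_jk),\qquad n_j\ge N_j,\quad|a_j|=1.
\end{equation}
By (\ref{compare}), each of its limits $\varphi$ in Lemma \ref{hol} satisfies
$$
\im(k\varphi(z))=\lim_{j\to\infty}\im\delta_z^{R_j}(k),\qquad z\in Z.
$$
Since $G$ is connected, this and the normalization at infinity determine $\varphi$. We write $\Phi(z,k)=k\varphi(z)$ and $\Phi(z,0)=0$. Then $\Phi$ is holomorphic in $z\in G$, and $k\varphi_j\to\Phi(\cdot,k)$ for every sequence (\ref{seq}). By (\ref{ext}), the conductivities $\widetilde\sigma_n$ lead to the same function $\Phi$.

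\begin{lemma}\label{loc}
Let $z\in G$.

(a) If $\delta\in\mathcal S_z\cup\widetilde{\mathcal S}_z$, then $\delta^{R_j}\to\Phi(z,\cdot)$ locally uniformly.

(b) If $\zeta\in\C$, $\delta\in\mathcal S_\zeta$, and $\delta^{R_j}(1)\to\Phi(z,1)$ along a subsequence, then $\zeta=z$.
\end{lemma}

{\it Proof.} Let $\delta\in\mathcal S_\zeta$ and $k\ne0$. Choose $n_j\ge N_j$ and $\zeta_j\to\zeta$ with $|\delta_{n_j}(\zeta_j,R_jk)-\delta(R_jk)|\le1$. By the second line of (\ref{compare}) we can choose $a_j$ in (\ref{seq}) so that $\delta^{R_j}(k)=k\varphi_j(\zeta_j)+o(1)$. Now Lemma \ref{hol} gives (b), and pointwise convergence in (a). The latter is locally uniform by compactness. The same argument applies to $\widetilde{\mathcal S}_z$. $\square$

\medskip
{\bf Fifth Step.}\\
We compare an arbitrary element of $\mathcal S$ with $\Phi$. Let $\delta,\delta'\in\mathcal S$ and $\eta=\delta-\delta'$. For every $c\in\mathbb R+i\pi\mathbb Z$ we have
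$$
|\partial_{\bar k}\eta|\le2|\sin\im\eta|\le2|\eta-c|.
$$
By the similarity principle, on any disc
\begin{equation}\label{sim}
\eta-c=e^sH,\qquad s\mbox{ continuous},\quad H\mbox{ holomorphic}.
\end{equation}

\begin{lemma}\label{liou}
Let $\delta\in\mathcal S$, and let $\Psi$ be the locally uniform limit of a subsequence of $\delta^{R_j}$. For every $z\in G$, the function $Y_z=\Psi-\Phi(z,\cdot)$ either vanishes identically or is an orientation preserving homeomorphism of $\C$.
\end{lemma}

{\it Proof.} Take $\delta'\in\mathcal S_z$. By Lemma \ref{loc}(a), $Y_z$ is a locally uniform limit of the functions $\eta(R_jk)/R_j$. Every complex number is a limit of numbers $c_j/R_j$ with $c_j\in\mathbb R+i\pi\mathbb Z$. So by (\ref{sim}), the image of a circle under $Y_z$ has nonnegative winding number about every point off it. Since $Y_z\in W^{1,4}_{loc}$, it is differentiable almost everywhere. At a point with negative Jacobian a small circle would give the winding number $-1$. Therefore
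\begin{equation}\label{jac}
|\partial_{\bar k}Y_z|\le|\partial_kY_z|\quad\mbox{for almost every }k.
\end{equation}

By (\ref{delta}), the function $Y_z(k)+kz$ is bounded by $C|k|$ and its $\partial_{\bar k}$ derivative by $2$, uniformly in $z\in G$. It is holomorphic in $z$ for each $k$. Hence it is a bounded holomorphic function of $z$ with values in $W^{1,4}(B_N)$, for every $N$, and it extends holomorphically to $z=\infty$. Its power series converge absolutely in this space. Covering $G\cup\{\infty\}$ by countably many discs, we obtain representatives $\alpha(z,k)$ of $\partial_kY_z$ and $\beta(z,k)$ of $\partial_{\bar k}Y_z$ such that, for almost every $k$, the functions $\alpha+z$ and $\beta$ are holomorphic in $G\cup\{\infty\}$. Applying (\ref{jac}) on a countable dense set of $z$, we may also assume that $|\beta|\le|\alpha|$ for all $z\in G$.

For these $k$, the quotient $\lambda(z,k)=\beta/\alpha$ extends holomorphically to the connected set $G\cup\{\infty\}$. It is bounded by $1$ and vanishes at $\infty$. Montel's theorem with the maximum principle, and the Schwarz lemma, give
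\begin{equation}\label{schwarz}
|\lambda(z,k)|\le\kappa_L<1\ \mbox{ for }z\in L,\qquad|\lambda(z,k)|\le1/|z|\ \mbox{ for }|z|>1.
\end{equation}
Here $L\subset G$ is any compact set, and $\kappa_L$ does not depend on $k$. Thus for each $z\in G$ the function $Y_z$ solves the uniformly elliptic Beltrami equation
$$
\partial_{\bar k}Y_z=\lambda(z,k)\,\partial_kY_z\quad\mbox{in }\C,
$$
whose coefficient depends holomorphically on $z$.

Let $w_z$ be the quasiconformal solution fixing $0,1,\infty$. By the theorem of Ahlfors and Bers \cite{AB}, $w_z(k)$ is holomorphic in $z$. By Stoilow's factorization, $Y_z=\Pi_z\circ w_z$ with $\Pi_z$ entire. If $w_z$ is $K$-quasiconformal, then $|w_z(k)|\ge c|k|^{1/K}$ for $|k|\ge1$. As $Y_z(k)=O(|k|)$, the function $\Pi_z$ is a polynomial of degree at most $K$, and by (\ref{schwarz}) this bound is locally uniform in $z$. Lagrange interpolation at the distinct nodes $w_z(0),\dots,w_z(l)$, with an integer $l\ge K$, shows that the coefficients of $\Pi_z$ are holomorphic in $G$.

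For $|z|>3$, (\ref{schwarz}) allows $K<2$, so the coefficients of order two and higher vanish there. They therefore vanish in all of $G$. Since $Y_z(0)=0$, we obtain $Y_z=c(z)w_z$ with $c(z)\in\C$. $\square$

\medskip
{\bf Sixth Step.}\\
We complete the proof of Theorem \ref{core}. Let $z\in G$ be regular and $k_0\ne0$. By (\ref{onto}) there are $\zeta\in\C$ and $\delta\in\mathcal S_\zeta$ with $\delta(k_0)=\widetilde\delta_z(k_0)$. The function $\eta=\delta-\widetilde\delta_z$ vanishes at $0$ and at $k_0$. Along a subsequence, $\eta(R_jk)/R_j$ tends to the function $Y_z$ of Lemma \ref{liou}. If $Y_z$ were a homeomorphism, $\eta$ would have winding number one on $|k|=R_j$ for large $j$ in this subsequence. By (\ref{sim}) it would then have only one zero in $B_{R_j}$. Hence $Y_z\equiv0$. Lemma \ref{loc}(b) gives $\zeta=z$, so $\delta=\delta_z$. As $k_0$ was arbitrary, $\delta_z=\widetilde\delta_z$.

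By (\ref{good}), $\re f^a=\re\widetilde f^a$ almost everywhere in $G$ for $a\in\{1,i\}$ and nonzero $k\in\mathbb Q+i\mathbb Q$. The conductivities $1/\sigma_n$ have the solutions $-if_n^{ia}$, and (\ref{conv}) and (\ref{ext}) hold for the pair $1/\sigma_n$, $1/\widetilde\sigma_n$ as well. The same argument therefore gives equality of the imaginary parts. In particular
$$
f^1(\cdot,R_j)=\widetilde f^1(\cdot,R_j)\quad\mbox{almost everywhere in }G.
$$

For fixed $k=R_j$, the fields $\sigma_n^{1/2}\nabla\re f_n^1$ are bounded in $L^2_{loc}(G)$ by (\ref{area}), since their squared length is $|kf^1_n|^2J_{\varphi^1_n}$. Let $\xi$ be a weak limit. Since $\sigma_n^{\pm1/2}\to\sigma^{\pm1/2}$ in $L^2_{loc}(G)$, we get $\nabla\re f^1=\sigma^{-1/2}\xi$ and $\nabla\im f^1=\sigma^{1/2}\xi^\perp$. So $f^1(\cdot,R_j)$ is a $\sigma$-solution in $G$, and likewise a $\widetilde\sigma$-solution.

Suppose that $\sigma\ne\widetilde\sigma$ on a compact set $E\subset G$ of positive area. Then $Df^1(\cdot,R_j)=0$, and so $D\varphi^1(\cdot,R_j)=0$, almost everywhere on $E$. Take $k=1$ and $a_j=1$ in (\ref{seq}). By the weak convergence as $n\to\infty$, we may choose $n_j$ so large that
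$$
\left|\int_E\partial_z\varphi_j\,\overline{\partial_z\Phi(z,1)}\,dx\right|\le\frac1j.
$$
Letting $j\to\infty$ gives $\int_E|\partial_z\Phi(z,1)|^2dx=0$. This is impossible for a nonconstant holomorphic function. Theorem \ref{core} is proved.

\medskip
{\bf Seventh Step.}\\
We now assume the hypotheses of Theorem \ref{main}. In this step we move the data to a circle, smooth the conductivities, and settle the simply connected case.

M\"obius maps with pole outside $\overline\Omega$ preserve (\ref{L1}) and (\ref{Q}). So we may assume that $\overline\Omega\subset B_{1/4}$ and that $\Gamma$ meets the outer boundary curve $\Sigma$. Choose a short open arc $\Gamma'$ with closure in $\Gamma\cap\Sigma$. Attach to $\Omega$ from outside a thin closed Jordan region $F_0\subset B_{1/4}$ with smooth boundary, such that $F_0\cap\overline\Omega=\Sigma\setminus\Gamma'$. Let $F$ be the union of $F_0$ and the bounded components of $\C\setminus\Omega$. Then $G=\C\setminus F$ is connected and contains $\Omega$.

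Extend $\gamma$ and $\widetilde\gamma$ by $1$ outside $\Omega$. Put $B=B_{1/2}$ and $A=\{1/3<|z|<1/2\}$. For smooth real $h$ on $\partial B$ let
$$
P(h)=\inf\left\{\int_B\gamma|\nabla w|^2dx;\ w\in W^{1,p}(B),\ w|_{\partial B}=h,\ w=0\mbox{ on }F\right\}.
$$
By truncation it suffices to use bounded competitors. One of finite energy belongs to $H^1(B\setminus\overline\Omega)$, so its trace on $\partial\Omega$ is in $H^{1/2}\cap L^\infty$. This trace is supported in $\overline{\Gamma'}$. Replacing $w$ in $\Omega$ by an almost minimizing function for the other conductivity, we see that $P=\widetilde P$.

Let $\rho_n\ge0$ be a radial mollifier supported in $B_{1/n}$, and let $d$ be the signed distance to $\partial F$, positive in $G$. For large $n$ define
$$
\begin{array}{lll}
\gamma_n=\gamma*\rho_n,&F_n=\{d\le1/n\}&\mbox{if }p=\infty,\\[2pt]
\gamma_n=1/(\gamma^{-1}*\rho_n),\quad&F_n=\{d\le-1/n\}\quad&\mbox{if }p=1.
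\end{array}
$$
In both cases $\gamma_n\to\gamma$ almost everywhere, and $\gamma_n^{\pm1}\le\gamma^{\pm1}*\rho_n$ by Jensen's inequality. Hence $\gamma_n^{\pm1}\to\gamma^{\pm1}$ in $L^1_{loc}(\C)$. Let $w_n$ solve $\operatorname{div}(\gamma_n\nabla w_n)=0$ in $B\setminus F_n$, with $w_n=h$ on $\partial B$ and $w_n=0$ on $F_n$. Let $P_n(h)=\int_B\gamma_n|\nabla w_n|^2dx$. We claim that
\begin{equation}\label{Pn}
P_n(h)\to P(h).
\end{equation}
For a function $w$ which is harmonic in $A$, let $S_nw$ be $w*\rho_n$ in $B_{2/5}$ and $w$ in the rest of $B$. The two expressions agree near $\partial B_{2/5}$ by the mean value property.

Let $p=\infty$. The function $S_nw_n$ is a competitor for $P(h)$, and Jensen's inequality gives
$$
\int_{B_{2/5}}\gamma|\nabla S_nw_n|^2dx\le\int_{B_{2/5+1/n}}\gamma_n|\nabla w_n|^2dx.
$$
Since $\nabla w_n$ is uniformly bounded near $\partial B_{2/5}$, we get $P(h)\le P_n(h)+O(1/n)$. Conversely, multiply a Lipschitz competitor by $\min(1,(d/\epsilon-1)_+)$. As $\epsilon\to0$ the gradients stay bounded and converge almost everywhere. So it suffices to use competitors $w$ vanishing near $F$. For these, $\limsup P_n(h)\le\lim\int_B\gamma_n|\nabla w|^2dx=\int_B\gamma|\nabla w|^2dx$.

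Let $p=1$. It suffices to use competitors $w$ which are harmonic in $A$. Then $S_nw$ vanishes on $F_n$, and the Cauchy--Schwarz inequality gives
$$
\gamma_n|\nabla(w*\rho_n)|^2\le(\gamma|\nabla w|^2)*\rho_n.
$$
Hence $\limsup P_n(h)\le P(h)$. Conversely, if $\gamma_n^{1/2}\nabla w_n\to\xi$ weakly in $L^2(B)$ along a subsequence, then $\nabla w_n\to\gamma^{-1/2}\xi$ weakly in $L^1(B)$. The limit of $w_n$ is a competitor for $P(h)$ with energy $\|\xi\|^2_{L^2}\le\liminf P_n(h)$. This proves (\ref{Pn}), and shows that this limit is a minimizer.

The form $P_n-\widetilde P_n$ is given by the symmetric operator $h\mapsto\partial_\nu(w_n-\widetilde w_n)$. The function $w_n-\widetilde w_n$ is harmonic in $A$, vanishes on $\partial B$, and has $H^1(A)$ norm at most $C\|h\|_{H^{1/2}}$. So these operators are uniformly bounded from $H^{1/2}$ to every $C^l$. They tend weakly to zero by (\ref{Pn}) and $P=\widetilde P$. Splitting $h$ into low and high frequencies and using the symmetry, we find
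\begin{equation}\label{norm}
|P_n(h)-\widetilde P_n(h)|\le o(1)\|h\|^2_{H^{1/2}},\qquad\partial_\nu(\omega_n-\widetilde\omega_n)\to0\mbox{ uniformly on }\partial B.
\end{equation}
Here and below $\omega_n$ denotes $w_n$ for $h=1$.

Now suppose that $\Omega$ is simply connected. Then $F_n$ is a Jordan region. The least $\gamma_n$-energy in $B$ of a function which has trace $g$ and is constant on $F_n$ is
$$
\mathcal R_n(g)=\min_{c\in\mathbb R}P_n(g-c)=P_n(g)-P_n(g,1)^2/P_n(1),
$$
where $P_n(\cdot,\cdot)$ is the associated bilinear form. We have $P(1)>0$ because $1/\gamma\in L^1$. So by (\ref{norm}),
\begin{equation}\label{R}
\mathcal R_n-\widetilde{\mathcal R}_n\to0\quad\mbox{uniformly on bounded subsets of }H^{1/2}(\partial B).
\end{equation}
For smooth $h$ on $\partial B_1$ put
\begin{equation}\label{T}
\mathcal T_n(h)=\inf\left\{\int_{B_1\setminus B}|\nabla w|^2dx+\mathcal R_n(w|_{\partial B});\ w\in H^1(B_1\setminus\overline B),\ w|_{\partial B_1}=h\right\}.
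\end{equation}
Since $\mathcal R_n\ge0$, comparison with a function vanishing on $\partial B$ restricts the infimum to a bounded set independent of $n$. Hence $\mathcal T_n(h)-\widetilde{\mathcal T}_n(h)\to0$.

Let $\chi_n\ge0$ be smooth and positive exactly in the interior of $F_n$. As $M\to\infty$, the Dirichlet-to-Neumann form of $\gamma_n+M\chi_n$ in $B_1$ increases to $\mathcal T_n$. All these forms are bounded by $C\|h\|^2_{H^{1/2}}$. Using a countable dense set of $h$, we can choose $M_n$ such that $\sigma_n=\gamma_n+M_n\chi_n$ satisfies
\begin{equation}\label{diag}
\int_{\partial B_1}h\Lambda_nh\,ds-\mathcal T_n(h)\to0\quad\mbox{for every smooth }h.
\end{equation}
Define $\widetilde\sigma_n$ in the same way. Then (\ref{data}) holds. On a compact subset of $G$ we have $\sigma_n=\gamma_n$ for large $n$, so (\ref{conv}) holds with the limits $\gamma$ and $\widetilde\gamma$. Theorem \ref{core} gives $\gamma=\widetilde\gamma$.

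\medskip
{\bf Eighth Step.}\\
If $\Omega$ has holes, a large conductivity no longer forces the components of $F$ to have the same voltage. We use instead the classical device of dividing by a positive solution which vanishes on $F$.

Extend $\omega_n$ by $1$ outside $B$. Then $0<\omega_n\le1$ outside $F_n$. Testing the equation with $\chi^2/\omega_n$, where $\chi\in C_0^\infty(G\cap B)$, gives for large $n$
$$
\int\gamma_n\chi^2|\nabla\log\omega_n|^2dx\le4\int\gamma_n|\nabla\chi|^2dx.
$$
So $\nabla\log\omega_n$ is bounded in $L^1_{loc}(G\cap B)$. Since $\log\omega_n$ obeys the maximum and minimum principles, (\ref{osc}) bounds its oscillation on small discs. (Compare the planar Harnack inequality of Bella and Sch\"affner \cite{BS}.) In $A$, $\omega_n$ dominates the harmonic function equal to $0$ on the inner circle and $1$ on the outer one. As $G\cap B$ is connected, $\omega_n\ge c_L>0$ on each compact $L\subset G$ for large $n$. Passing to a subsequence, we have $\omega_n\to\omega$ almost everywhere, and likewise $\widetilde\omega_n\to\widetilde\omega$.

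For smooth $v$ in $\overline B$, Green's formula gives
$$
\int_B\gamma_n|\nabla(\omega_nv)|^2dx=\int_B\gamma_n\omega_n^2|\nabla v|^2dx+\int_{\partial B}v^2\partial_\nu\omega_n\,ds.
$$
By Hopf's lemma, $w_n/\omega_n$ is smooth up to $\partial F_n$, and it can be extended smoothly to $F_n$. Hence the least energy in $B$ for the weight $\gamma_n\omega_n^2$ and the trace $g$ is
$$
\mathcal R_n(g)=P_n(g)-\int_{\partial B}g^2\partial_\nu\omega_n\,ds.
$$
By (\ref{norm}), this new form $\mathcal R_n$ also satisfies (\ref{R}). Define $\mathcal T_n$ by (\ref{T}). It is the least energy in $B_1$ for the continuous weight $\gamma_n\omega_n^2$. Choose smooth positive $\sigma_n$, equal to $1$ for $|z|\ge3/4$, with
$$
\gamma_n\omega_n^2\le\sigma_n\le\gamma_n\omega_n^2+\epsilon_n.
$$
If $\epsilon_n\to0$ fast enough, then (\ref{diag}) holds. The bounds on $\omega_n$ give $\sigma_n^{\pm1}\to(\gamma\omega^2)^{\pm1}$ in $L^1_{loc}(G)$. Doing the same for $\widetilde\gamma$, we obtain from Theorem \ref{core}
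\begin{equation}\label{doob}
\sigma:=\gamma\omega^2=\widetilde\gamma\widetilde\omega^2\quad\mbox{in }G.
\end{equation}
In particular $\omega=\widetilde\omega$ in $(G\cap B)\setminus\overline\Omega$, where both are harmonic.

It remains to remove the factors. Given a point of $\Omega$, take a smooth simply connected domain $U\Subset G\cap B$ which contains it and has a boundary arc $\Gamma_U$ with closure outside $\overline\Omega$. A thin neighborhood of a path leaving $\Omega$ through $\Gamma'$ will do. We claim that, for $g\in H^{1/2}(\partial U)\cap L^\infty(\partial U)$ supported in $\Gamma_U$,
\begin{equation}\label{ground}
Q^p_{\gamma,U}(g)=Q^p_{\sigma,U}(g/\omega)+\int_{\Gamma_U}g^2\,\frac{\partial_\nu\omega}{\omega}\,ds.
\end{equation}

For $p=1$, let $\mathcal A$ consist of the bounded functions in $W^{1,1}(U)$ with finite energy and trace supported in $\Gamma_U$. For $p=\infty$, let $\mathcal A$ consist of the limits, almost everywhere and in energy, of uniformly bounded sequences of Lipschitz functions with a common trace supported in $\Gamma_U$. The weights $\gamma$ and $\sigma$ are comparable in $U$ and define the same class. Both infima in (\ref{ground}) may be taken over $\mathcal A$.

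The class $\mathcal A$ is closed under products and under multiplication by $\omega^{\pm1}$. For $p=1$ this is the product rule. For $p=\infty$ we use in addition that $S_n\omega_n$ is a minimizing sequence for $P(1)$. By the parallelogram law it converges in energy, and its limit is $\omega$. These Lipschitz functions lie between two positive constants on $U$. They converge smoothly near $\overline{\Gamma_U}$, so after a cutoff we may assume that they equal $\omega$ there. The product rule and dominated convergence now give the assertion.

By minimality, $\int\gamma\nabla\omega\cdot\nabla\psi\,dx=0$ for all $\psi\in W^{1,p}$ with finite energy and compact support in $G\cap B$. It follows that
$$
\int_U\gamma\nabla\omega\cdot\nabla\psi\,dx=\int_{\Gamma_U}\psi\,\partial_\nu\omega\,ds,\qquad\psi\in\mathcal A.
$$
Indeed, by the definition of $\mathcal A$ it suffices to consider $\psi\in W^{1,p}(U)$. Split it into a part supported near $\overline{\Gamma_U}$, where $\gamma=1$ and $\omega$ is harmonic, and a part with zero trace, which we extend by zero. For $v\in\mathcal A$, we use this with $\psi=\omega v^2$ in the identity
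$$
\gamma|\nabla(\omega v)|^2=\sigma|\nabla v|^2+\gamma\nabla\omega\cdot\nabla(\omega v^2).
$$
Integration over $U$ and minimization give (\ref{ground}).

By (\ref{doob}), the right side of (\ref{ground}) is the same for $\gamma$ and $\widetilde\gamma$. So the two conductivities have the same partial data on $\Gamma_U$ in the simply connected domain $U$. By the Seventh Step they agree almost everywhere in $U$. Such domains cover $\Omega$, and Theorem \ref{main} is proved.

\medskip
{\bf Ninth Step.}\\
Finally we prove Theorem \ref{sharp}. For $l\ge1$ choose $t_l\ge2^{l+2}$ with $\Theta(t_l)\le2^{-l}t_l$. Let $m(r)=t_l$ on adjacent intervals of length $1/t_l$ which accumulate at $1/2$ from the right, and $m(r)=1$ on the rest of $(1/2,1)$. Then $\Theta(m)$ is integrable, while $m$ is not integrable near $1/2$. In $B_{1/2}$ we put $\gamma=1$ and $\widetilde\gamma=2$.

First let $\gamma=\widetilde\gamma=1/m(|z|)$ for $|z|>1/2$. Given a small $\epsilon>0$, choose $r_\epsilon>1/2$ such that $I=\int_{r_\epsilon}^{1/2+\epsilon}m\,dr\ge1/\epsilon$. Let $\chi$ be the radial Lipschitz function which equals $0$ for $r\le r_\epsilon$, equals $1$ for $r\ge1/2+\epsilon$, and has derivative $m/I$ in between. Its energy is at most $2\pi\epsilon$. If $u$ is a bounded competitor of finite energy, then $\chi u$ is a competitor vanishing in $B_{1/2}$. As $\epsilon\to0$, its energy tends to that of $u$ in the annulus. So the data do not depend on the conductivity in $B_{1/2}$.

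Next let $\gamma=\widetilde\gamma=m(|z|)$ for $|z|>1/2$. A competitor $u$ of finite energy lies in $H^1(B_1)$, and $\int_0^{2\pi}|\partial_\theta u(re^{i\theta})|^2d\theta\to0$ along a sequence $r\downarrow1/2$. Its trace on $\partial B_{1/2}$ is therefore constant, and $u$ can be replaced in $B_{1/2}$ by this constant. Again the two sets of data coincide. $\square$

\end{document}
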